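\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{cor}[theorem]{{\sc Corollary}}
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{prop}[theorem]{{\sc Proposition}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{{\sc Remark}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
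\title{A de Jong theorem for random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of de Jong's CLT for matrix-valued $U$-statistics and, more generally, for Hermitian matrices that are arbitrary functions of independent random variables. If a Lindeberg type quantity and two contraction norms of the discrete Hessian are small, then the whole spectrum, including edges and outliers, is close to that of the Gaussian matrix with the same mean and covariance. The bounds are non-asymptotic, logarithmic in the dimension, and assume nothing about the covariance. This extends the universality principle of Brailovskaya and van Handel from sums of independent matrices to nonlinear statistics. As an application we locate the spectrum of weighted and deformed matrices of pairwise degenerate $U$-statistics of any order, in a range of dimensions that is optimal up to logarithms.
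\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and overview}
Let $W=\sum_{|J|=p}W_J$ be a completely degenerate $U$-statistic of independent variables $X_1,\dots,X_n$. Thus $W_J$ is a function of $(X_i)_{i\in J}$ with mean zero in each argument. Suppose that $W$ is real with variance one, and let $\varrho^2=\max_i\sum_{J\ni i}\E W_J^2$. De Jong \cite{dJ87,dJ90} proved that $W$ is asymptotically normal if $\E W^4\to3$ and $\varrho\to0$. After the Wasserstein bound of D\"obler and Peccati \cite{DP17}, D\"obler \cite{Do23} obtained the Berry--Esseen bound
\begin{equation}\label{doebler}
\sup_{x\in\R}\bigl|\P(W\le x)-\Phi(x)\bigr|\le 11.9\sqrt{|\E W^4-3|}+C_p\,\varrho .
\end{equation}
The fourth moment serves here to control contractions of the kernels. So a statistic with no influential variable and with small contractions may be replaced by a Gaussian variable of the same variance.

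In high-dimensional statistics one meets whole $d\times d$ arrays of such statistics, for instance kernel matrices and matrices of pairwise dependence measures, and inference is based on their eigenvalues. A CLT for the joint law of the entries is then too much to ask. For the normalized Gram matrix of $d$ Gaussian vectors in $\R^m$, convergence of the joint law in total variation needs $m\gg d^3$ \cite{BDER}, whereas the spectrum is that of a Gaussian matrix as soon as $m\gg d$. The natural question is the following.
\begin{quote}
When does a matrix-valued $U$-statistic $W$ have the same spectrum as the Gaussian matrix $G$ with the same mean and covariance?
\end{quote}

For $p=1$, that is, for sums of independent matrices, Brailovskaya and van Handel \cite{BvH} showed that a Lindeberg type condition suffices. Since the spectrum of $G$ is described by free probability under mild conditions \cite{BBvH,BCSvH}, this locates the extreme eigenvalues of such sums to leading order. For $p\ge2$, the general results known to us bound $\|W\|$ only up to constant or logarithmic factors.

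The purpose of this paper is to give an answer for every $p$, and in fact for every function of independent variables. Theorem \ref{main} compares $W$ with $G$ in three ways: through the spectrum in Hausdorff distance, through the law of the largest eigenvalue, and through a Berry--Esseen bound for the mean spectral distribution. The last of these needs only the two de Jong type conditions, namely small influences and a small operator norm of the Hessian. The first two involve a further contraction norm, which is redundant for $d=1$. We show by example that it cannot be omitted for matrices.

The conditions can be checked even when the interaction is dense. Theorem \ref{kernel} treats matrices whose $(a,b)$ entry is a weighted degenerate $U$-statistic of two samples $a$ and $b$ of size $m$, with a bounded product kernel of order $p$ in each sample. If the weights come from any $\Delta$-regular graph, then the spectrum converges to $[-2,2]$, without outliers, throughout the range $1\ll\Delta\ll m^p$, up to logarithms.

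\subsection{Further related references}
Multivariate de Jong theorems for the joint law are proved in \cite{DP17,FK}. Norm bounds for nonlinear matrix functions follow from matrix Efron--Stein and Poincar\'e inequalities \cite{PMT,HT}, and from iterated Khintchine and Rosenthal inequalities \cite{HP,MW,BLNvH}. The sharp theory of \cite{BvH} has been extended to certain Markovian sums in \cite{VWS}. Unweighted inner-product kernel matrices have been analysed by methods specific to that model, both in the bulk \cite{CS,LY,DLMY} and at the edge \cite{FM,KNH}.

Our proof uses several known ideas. Gaussian interpolation of resolvent powers, combined with H\"older's inequality for traces, is the method of \cite{BvH}. Integrating by parts twice is the mechanism of second order Poincar\'e inequalities \cite{Ch,NPR}, which we use through the calculus on product spaces of \cite{DH,Do24}. Suprema over inserted matrices go back to Tropp's alignment parameter \cite{Tr}, and the estimation of a matrix word by flattenings goes back to \cite{HP,Bu}. The smoothing of a maximum is as in \cite{CCK}. What is added here is the identification of the contraction norms that govern a nonlinear matrix, and a class of test functions that lets these tools work together.

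Section \ref{sec:results} contains the notation and the results. Theorem \ref{main} is proved in Section \ref{sec:proof}, and the applications in Section \ref{sec:appl}.

\section{Framework and main results}\label{sec:results}
Let $X=(X_1,\dots,X_n)$ have independent coordinates, where $X_i$ has law $\mu_i$ on a space $E_i$. Let $W=W(X)$ be a square-integrable Hermitian $d\times d$ matrix, and let $G$ be the Gaussian Hermitian matrix with $\E G=\E W$ and $\E[G\otimes G]=\E[W\otimes W]$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, $\|\cdot\|_t$ for the norm of $L^t(\P)$, and $d_H$ for the Hausdorff distance. Unless stated otherwise, $c$ and $C$ are positive absolute constants.

Let $\nu=\sum_i\mu_i$, viewed as a measure on the set of pairs $\alpha=(i,y)$ with $y\in E_i$. Integrals $d\alpha$, $d\beta$ are taken with respect to $\nu$. Let $x^\alpha$ be the point $x$ with $x_i$ replaced by $y$, and put
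\[
D_\alpha f(x)=f(x^\alpha)-f(x),\qquad \nabla_\alpha f(x)=D_\alpha f(x)-\int D_{(i,z)}f(x)\,\mu_i(dz).
\]
Note that $\nabla_\alpha f(x)$ is centered in $y$ and does not depend on $x_i$. The \emph{discrete Hessian} is $H_{\alpha\beta}=D_\alpha D_\beta W$ if $\alpha$ and $\beta$ refer to different coordinates, and $H_{\alpha\beta}=0$ otherwise. Define
\begin{align*}
\sigma_x^2&=\max\Bigl\{\Bigl\|\int (D_\alpha W(x))^2d\alpha\Bigr\|,\ \Bigl\|\iint H_{\alpha\beta}(x)^2d\alpha\,d\beta\Bigr\|\Bigr\},\\
R_{x,\beta}^2&=\max\Bigl\{\|D_\beta W(x)\|^2,\ \Bigl\|\int H_{\alpha\beta}(x)^2d\alpha\Bigr\|\Bigr\},\\
\chi_x&=\text{the norm of the operator on $L^2(\nu;\C^d)$ with kernel $H_{\alpha\beta}(x)$},\\
\tau_{x,x'}^2&=\sup_{|u|\le1,\ \|Y\|\le1}\int\Bigl|\int u^*H_{\alpha\beta}(x)\,Y\,\nabla_\beta W(x')\,d\beta\Bigr|^2d\alpha .
\end{align*}
For $s\in[0,1]$, let $X^s$ be obtained from $X$ by keeping each coordinate with probability $s$ and resampling it otherwise, independently. Fix $r\ge\max\{4,\log d\}$ and put
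\[
\sigma=\|\sigma_X\|_r,\quad R=\Bigl(\E\int R_{X,\beta}^r\,d\beta\Bigr)^{1/r},\quad\chi=\|\chi_X\|_r,\quad\tau=\sup_s\|\tau_{X,X^s}\|_{r/2}.
\]
We assume that these numbers are finite. The first is the scale of $W-\E W$, and $R$ is a Lindeberg type quantity. The contraction norms $\chi$ and $\tau$ vanish for sums of independent matrices, and $\tau\le\sigma\chi$ if $d=1$. For a Rademacher quadratic form $\sum_{i<j}a_{ij}X_iX_j$ one has $\chi=2\|(a_{ij})\|$, so that smallness of $\chi$ is the eigenvalue condition of \cite{dJ87}. Our error term is
\[
\omega=\bigl(\sigma^2R+\sigma^2\chi+\sigma\tau\bigr)^{1/3}+\bigl(\sigma^3R\bigr)^{1/4}+R ,
\]
and $\omega_0$ denotes the same expression without the term $\sigma\tau$.

\begin{theorem}\label{main}
The following statements hold, also with $W$ and $G$ interchanged in {\rm(a)} and {\rm(b)}.
\begin{enumerate}[\rm(a)]
\item For every nonempty compact set $K\subset\R$ and every $\epsilon>Cr\omega$,
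\[
\P\bigl(d_H(\spec W,K)>7\epsilon\bigr)\le3\,\P\bigl(d_H(\spec G,K)>\epsilon\bigr)+Cd^2e^{-r}.
\]
\item For all $x\in\R$ and $\epsilon>0$,
\[
\P\bigl(\lambda_{\max}(W)>x+\epsilon\bigr)\le\P\bigl(\lambda_{\max}(G)>x\bigr)+C(r\omega/\epsilon)^3+2de^{-r}.
\]
\item Let $\mathcal F_W(x)=d^{-1}\E\,\#\{j:\lambda_j(W)\le x\}$, and define $\mathcal F_G$ likewise. If $\mathcal F_G$ is $L$-Lipschitz, then
\[
\sup_{x\in\R}|\mathcal F_W(x)-\mathcal F_G(x)|\le C(L\omega_0)^{3/4}.
\]
\end{enumerate}
\end{theorem}

The set $K$ can be supplied by free probability. Write $G=\E W+\sum_lg_lA_l$ with independent standard normal $g_l$, and let $G_\free=\E W\otimes1+\sum_lA_l\otimes s_l$ with a free semicircular family $(s_l)$. Let $\sigma_G^2=\|\sum_lA_l^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $W$. By \cite[Theorem 2.2]{BCSvH}, for $d\ge2$ and $t\ge0$,
\[
\P\Bigl(d_H(\spec G,\spec G_\free)>C\sqrt{v\sigma_G}\,\bigl((\log d)^{3/4}+t\bigr)\Bigr)\le e^{-t^2}.
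\]
Taking $t=\sqrt r$, we get the following from Theorem \ref{main}(a).

\begin{cor}\label{free}
For $d\ge2$, with probability at least $1-Cd^2e^{-r}$,
\[
d_H(\spec W,\spec G_\free)\le C\bigl(r\omega+r^{3/4}\sqrt{v\sigma_G}\bigr).
\]
\end{cor}

For $U$-statistics with sparse interaction, the Lindeberg quantity controls everything.

\begin{cor}\label{sparse}
Let $W=\sum_{J\in\mathcal J}W_J$, where $W_J$ is a function of $(X_i)_{i\in J}$. Suppose that each index shares a set of $\mathcal J$ with at most $\Delta$ other indices. Then $\chi\le\sqrt\Delta\,R$ and $\tau\le2\sqrt\Delta\,\sigma R$. Hence $\omega\le C\bigl((1+\sqrt\Delta)\sigma^2R\bigr)^{1/3}+(\sigma^3R)^{1/4}+R$.
\end{cor}

We turn to a model with dense interaction. Let $X_{a,i}$, $a\le d$, $i\le m$, be i.i.d., where $d\ge2$ and $m\ge p$. Let $h$ be a bounded symmetric kernel of order $p$ that has mean zero in each argument and satisfies $\E h^2=1$. Let $A$ be a deterministic Hermitian matrix, and let $w$ be a real symmetric matrix with zero diagonal and $\sum_bw_{ab}^2\le1$ for all $a$. With $N=\binom mp$, put
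\begin{equation}\label{model}
W_{ab}=A_{ab}+\frac{w_{ab}}{\sqrt N}\sum_{|S|=p}h(X_{a,i},i\in S)\,h(X_{b,i},i\in S).
\end{equation}
Then $W-A$ is a completely degenerate matrix-valued $U$-statistic of order $2p$. Its Gaussian model is $G_{ab}=A_{ab}+w_{ab}g_{ab}$, with independent standard normal $g_{ab}=g_{ba}$. Write $w_*=\max|w_{ab}|$.

\begin{theorem}\label{kernel}
Let $W$ be given by \eqref{model}, and suppose that
\[
\eta:=\|w\|N^{-1/2}+m^{-1/2}+w_*\le1 .
\]
There is a constant $C$, depending only on $p$ and $\sup|h|$, such that $\omega\le Cr^C\eta^{1/4}$ whenever $r\ge\max\{4,\log(dm)\}$. In particular, with probability at least $1-C/(dm)$,
\[
d_H(\spec W,\spec G_\free)\le C\log^C(dm)\,\eta^{1/4}.
\]
\end{theorem}

\begin{remark}\label{rem}
\begin{enumerate}[(a)]
\item Let $A=0$, and let $\sqrt\Delta\,w$ be the adjacency matrix of a $\Delta$-regular graph. Then $\|w\|=\sqrt\Delta$ and $\spec G_\free=[-2,2]$. So $\spec W\to[-2,2]$ in probability if $d\to\infty$ and $\ell\le\Delta\le m^p/\ell$, where $\ell$ is a sufficiently large power of $\log(dm)$. The upper restriction is sharp up to logarithms. Indeed, for the complete graph $W$ is a Gram matrix minus its diagonal, so that $\lambda_{\min}(W)\ge-\sup|h|^2\sqrt{N/\Delta}$.

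\item The parameter $\tau$ cannot be omitted from Theorem \ref{main}(a) or (b). Take independent Rademacher variables $\xi_c$ and standard normal variables $\psi_{b,ac}$, where $a,c\le m$ and $b\le9m$. Let
\[
T_{ab}=\frac1{\sqrt{18}\,m}\sum_c(\psi_{b,ac}+\psi_{b,ca})\xi_c,\qquad W=\begin{pmatrix}0&T\\T^*&0\end{pmatrix}.
\]
For $r=3\log m$, a direct computation gives $\sigma=O(1)$ and $R+\chi=O(m^{-1/2})$, up to logarithms. The entries of $T$ are uncorrelated with variance $(1+1/m)/(9m)$, so $\|G\|\to4/3$. But given $\xi$, the columns of $T$ are independent Gaussian vectors with covariance $(I+\xi\xi^*/m)/(9m)$. Hence $\|W\|\ge|T^*\xi|/\sqrt m\to\sqrt2$. In this example all normalized trace moments of $W$ and $G$ have the same limits, so no condition on these moments can replace $\tau$.

\item We do not claim that the exponents in $\omega$ are optimal. For sums of independent matrices those of \cite{BvH} are somewhat better, and for $d=1$ the bound \eqref{doebler} has a better rate than Theorem \ref{main}(c).
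\end{enumerate}
\end{remark}

\section{Proof of Theorem \ref{main}}\label{sec:proof}
We first introduce the test functions. A \emph{word} of length $k$ is a multilinear form on $d\times d$ matrices of the type
\[
\Lambda[B_1,\dots,B_k]=u^*B_{\pi(1)}Y_1B_{\pi(2)}\cdots Y_{k-1}B_{\pi(k)}v,
\]
where $\pi$ is a permutation and $|u|,|v|,\|Y_l\|\le1$. For a tensor $T$ with $k$ matrix factors, let $\tn T$ be the supremum of $|\Lambda[T]|$ over all words. Clearly $\tn{B\otimes T}\le\|B\|\,\tn T$.

A smooth function $F>0$ on Hermitian matrices is called \emph{$\lambda$-regular} if its derivatives, extended complex linearly, satisfy
\begin{equation}\label{regular}
|F^{(k)}(M)[T]|\le k!\,\lambda^kF(M)\,\tn T\qquad\text{for all $k\ge1$, $M$ and $T$.}
\end{equation}
By duality, \eqref{regular} says that $F^{(k)}(M)$ is $k!\lambda^kF(M)$ times a convex combination of words. Convergent sums and integrals of $\lambda$-regular functions with positive weights are again $\lambda$-regular.

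\begin{lemma}\label{tests}
\begin{enumerate}[\rm(i)]
\item If $F$ is $\lambda$-regular, then $1/F$ is $2\lambda$-regular and $F/(1+F)$ is $4\lambda$-regular.
\item For $\theta>0$, the function $\tr e^{\theta M}$ is $\theta$-regular.
\item For $x\in\R$, $\epsilon>0$ and an integer $q\ge1$, the function
\[
Z_x(M)=\tr\bigl(1+(M-x)^2/\epsilon^2\bigr)^{-q}
\]
is $(2q/\epsilon)$-regular.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The product of two words in disjoint sets of arguments is a word, because $vu^*$ is a contraction. So Fa\`a di Bruno's formula gives
\[
|(1/F)^{(k)}[T]|\le\frac{\lambda^k}F\,\tn T\sum_{\mathcal P}|\mathcal P|!\prod_{b\in\mathcal P}|b|!=\frac{k!\,2^{k-1}\lambda^k}F\,\tn T,
\]
where $\mathcal P$ runs over the partitions of $\{1,\dots,k\}$. Apply this twice to $F/(1+F)=1/(1+1/F)$.

For (ii) and (iii), let $\rho$ be positive definite with trace one, let $Y_l$ be contractions, and consider
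\[
\Lambda_\zeta[B_1,\dots,B_k]=\tr\bigl(Y_1\rho^{\zeta_1}B_1\cdots Y_k\rho^{\zeta_k}B_k\bigr),\qquad\operatorname{Re}\zeta_l\ge0,\quad\sum_l\operatorname{Re}\zeta_l=1 .
\]
We claim that $|\Lambda_\zeta[T]|\le\tn T$. If some $\operatorname{Re}\zeta_l$ equals $1$, the other powers of $\rho$ are unitary. Rotating $\rho^{\zeta_l}$ to the front and diagonalizing it then writes $\Lambda_\zeta$ as a convex combination of words. By the three lines theorem, $\log\sup_{\operatorname{Im}\zeta}|\Lambda_\zeta[T]|$ is convex in $\operatorname{Re}\zeta$, and the claim follows.

By Duhamel's formula, the $k$-th derivative of $\tr e^{\theta M}$ is $\theta^k\tr e^{\theta M}$ times an average of such forms with permuted arguments, where $\rho$ is proportional to $e^{\theta M}$. This proves (ii).

With $z=x+i\epsilon$ we have $Z_x=\epsilon^{2q}\tr[(z-M)^{-q}(\bar z-M)^{-q}]$. Its $k$-th derivative has $2q(2q+1)\cdots(2q+k-1)\le k!(2q)^k$ terms. Each is $\epsilon^{2q}$ times the trace of a product of $B_1,\dots,B_k$ and $2q+k$ resolvents. By the claim, with $\rho$ proportional to $|z-M|^{-2q-k}$, each term is bounded by $\epsilon^{2q}\tr|z-M|^{-2q-k}\,\tn T\le\epsilon^{-k}Z_x\tn T$.
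\end{proof}

The next lemma bounds the tensors that arise in Taylor remainders. In it, $\alpha$ and $\beta$ may range over arbitrary measure spaces.

\begin{lemma}\label{sweep}
Let $A_\alpha$, $B^1_\beta,\dots,B^k_\beta$, $P_{\alpha\beta}$, $Q_{\alpha\beta}$ be Hermitian matrices. Suppose that
\begin{itemize}
\item $\int A_\alpha^2$, $\int(B^l_\beta)^2$, $\iint P_{\alpha\beta}^2$ and $\iint Q_{\alpha\beta}^2$ have norm at most $\mathsf s^2$;
\item for every $\beta$, $(B_\beta^l)^2$, $\int P_{\alpha\beta}^2d\alpha$ and $\int Q_{\alpha\beta}^2d\alpha$ have norm at most $\mathsf r^2$;
\item the operator with kernel $P_{\alpha\beta}$ has norm at most $\mathsf h$.
\end{itemize}
Put $\mathbf B_\beta=B^1_\beta\otimes\dots\otimes B^k_\beta$. Then
\begin{align}
\tn{\textstyle\int\mathbf B_\beta}&\le\mathsf s^2\mathsf r^{k-2}&&(k\ge2),\label{sw1}\\
\tn{\textstyle\iint\mathbf B_\beta\otimes P_{\alpha\beta}\otimes A_\alpha}&\le\mathsf s^2(\mathsf s+\mathsf h)\mathsf r^{k-1}&&(k\ge1),\label{sw2}\\
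\tn{\textstyle\iint\mathbf B_\beta\otimes P_{\alpha\beta}\otimes Q_{\alpha\beta}}&\le\mathsf s^2\mathsf r^{k}&&(k\ge1).\label{sw3}
\end{align}
\end{lemma}

\begin{proof}
Read a word from right to left. The first factor that carries an index \emph{opens} it, the last one \emph{closes} it by integration, and the others \emph{pass} it. After each factor we have a $\C^d$-valued $L^2$ function of the open indices. The word is thus a product of operators between $L^2$ spaces, in which the $Y_l$ are contractions.

A factor that opens all its indices has norm at most $\mathsf s$. A factor that closes all its indices is the adjoint of such an operator. A factor that passes $\beta$ acts separately for each $\beta$ and has norm at most $\mathsf r$, also if it opens or closes $\alpha$. The only other case is that $P$ opens one index and closes the other, with norm at most $\mathsf h$. This case does not occur in \eqref{sw3}, where all factors carry $\beta$. The numbers of factors that pass $\beta$ are $k-2$, $k-1$ and $k$, respectively.
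\end{proof}

\begin{lemma}\label{cov}
For square-integrable functions $f,g$ of $X$,
\[
\Cov(f,g)=\int_0^1\E\int D_\alpha f(X)\,\nabla_\alpha g(X^s)\,d\alpha\,ds .
\]
\end{lemma}

\begin{proof}
Since $\nabla_\alpha g$ is centered, we may replace $D_\alpha f$ by $\nabla_\alpha f$. In terms of the Hoeffding components, $\nabla_{(i,y)}g(x)=\sum_{J\ni i}g_J(x^{(i,y)})$. Hence the integrand of the $ds$ integral equals $\sum_{J\neq\emptyset}|J|s^{|J|-1}\E[f_Jg_J]$.
\end{proof}

The following comparison is the core of the proof.

\begin{prop}\label{compare}
Let $F\le1$ be $\lambda$-regular. If $\lambda\omega\le c$, then
\begin{equation}\label{comp}
\Bigl|\log\frac{\E F(W)+de^{-r}}{\E F(G)+de^{-r}}\Bigr|\le C(\lambda\omega)^3 .
\end{equation}
Suppose in addition that every $F^{(3)}(M)$ is a superposition, of total mass at most $\lambda^3$, of forms $d^{-1}\tr(Y_1B_{\pi(1)}Y_2B_{\pi(2)}Y_3B_{\pi(3)})$ with contractions $Y_l$. Then $\lambda\omega_0\le c$ implies $|\E F(W)-\E F(G)|\le C(\lambda\omega_0)^3$.
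\end{prop}

\begin{proof}
We may assume that $R>0$, as otherwise $W$ is constant. Put $\bar R=3e^2R$, and choose $c$ so small that $\lambda\bar R\le1/2$. Take $G$ independent of all other variables, and let
\[
M=\E W+\sqrt t\,(W-\E W)+\sqrt{1-t}\,(G-\E W),\qquad\varphi(t)=\E F(M).
\]
With $\Sigma=\E[(W-\E W)^{\otimes2}]$, Gaussian integration by parts gives, for $0<t<1$,
\begin{equation}\label{deriv}
\varphi'(t)=\frac1{2\sqrt t}\,\E F^{(1)}(M)[W-\E W]-\frac12\,\E F^{(2)}(M)[\Sigma].
\end{equation}

We record three facts for repeated use. First, by \eqref{regular} and $F\le1$, the Taylor series of $F^{(j)}(M+B)$ at $M$ converges to it when $\lambda\|B\|<1$. Second, if $\Theta\ge0$ and $\|\Theta\|_{r/3}\le\theta$, then splitting at $\Theta=e^3\theta$ gives
\begin{equation}\label{holder}
\E[\Theta F(M)]\le e^3\theta\bigl(\varphi(t)+e^{-r}\bigr).
\end{equation}
Third, centering in an index increases neither the integral of a square over that index nor the norm of a kernel operator. In particular $\|\int(\nabla_\alpha W(x))^2d\alpha\|\le\sigma_x^2$.

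In each of the next two steps, $\hat\sigma$ and $\hat\chi$ denote the maxima of $\sigma_x$ and $\chi_x$ over the at most three points involved, each of which has the law of $X$. We shall also define a size $\hat R_\beta$ for each index, such that
\[
\E\int\hat R_\beta^r\le(3R)^r\qquad\text{and}\qquad\int\hat R_\beta^2\le Cd\hat\sigma^2 .
\]
In both steps the first bound is immediate, and the second follows by bounding norms of positive matrices by traces. We call $\beta$ \emph{small} if $\hat R_\beta\le\bar R$, and \emph{large} otherwise. The variable $I=\int(\hat R_\beta/\bar R)^r$ satisfies $\E I\le e^{-2r}$. Moreover,
\[
\int_{\rm large}\hat R_\beta^3\le\bar R^3I,\qquad\int_{\rm large}\hat R_\beta^2\le\min\{\bar R^2I,\,Cd\hat\sigma^2\}\le C\sqrt{dI}\,\bar R\hat\sigma .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{large}
\E\int_{\rm large}\bigl(\hat\sigma\hat R_\beta^2+\hat R_\beta^3\bigr)\le C(\sigma^2R+R^3)\,de^{-r}.
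\end{equation}

\emph{Step 1: the first integration by parts.} Put $B_\beta=\sqrt t\,D_\beta W(X)$. By Lemma \ref{cov}, applied conditionally on $G$,
\[
\E F^{(1)}(M)[W-\E W]=\int_0^1\E\int\bigl(F^{(1)}(M+B_\beta)-F^{(1)}(M)\bigr)[\nabla_\beta W(X^s)]\,d\beta\,ds .
\]
Since $\nabla_\beta W(X^s)$ is centered, the term linear in $B_\beta$ contributes $\sqrt t\,F^{(2)}(M)[\Gamma_s]$ to the inner integral, where
\[
\Gamma_s=\Gamma(X,X^s),\qquad\Gamma(x,x')=\int\nabla_\alpha W(x)\otimes\nabla_\alpha W(x')\,d\alpha .
\]
Lemma \ref{cov} also gives $\int_0^1\E\Gamma_s\,ds=\Sigma$.

Let $\hat R_\beta=\max\{\|D_\beta W(X)\|,\|\nabla_\beta W(X^s)\|\}$. For a large index, the Taylor remainder is at most $C\lambda^3\hat R_\beta^3$. On the small indices we expand to all orders, so that every derivative is evaluated at the same point $M$. By \eqref{regular} and \eqref{sw1}, the integrated remainder is at most
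\[
\sum_{k\ge2}(k+1)\lambda^{k+1}\hat\sigma^2\bar R^{k-1}F(M)\le C\lambda^3\hat\sigma^2R\,F(M).
\]
Together with \eqref{deriv}, \eqref{holder} and \eqref{large}, this yields
\begin{equation}\label{step1}
\Bigl|\varphi'(t)-\frac12\int_0^1\E F^{(2)}(M)[\Gamma_s-\E\Gamma_s]\,ds\Bigr|\le\frac C{\sqrt t}(\lambda\omega_0)^3\bigl(\varphi(t)+de^{-r}\bigr).
\end{equation}

\emph{Step 2: the second integration by parts.} Fix $s$. The pairs $(X_j,X_j^s)$ are independent, with laws $\hat\mu_j$, say. We apply Lemma \ref{cov} to these pairs. Let $s'$ be the new parameter and $(U,V)$ the resampled version of $(X,X^s)$. Writing out the centering in $\nabla$, we find that $\E F^{(2)}(M)[\Gamma_s-\E\Gamma_s]$ is the average over $s'$ of $\E[\mathcal I_1-\mathcal I_2]$. Here $\mathcal I_1$ and $\mathcal I_2$ both have the form
\[
\int\bigl(F^{(2)}(M+B_\beta)-F^{(2)}(M)\bigr)[\Xi_\beta],
\]
where now $\beta=(j,y,z,z')$ and
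\[
B_\beta=\sqrt t\,D_{(j,y)}W(X),\qquad\Xi_\beta=\Gamma\bigl(U^{(j,z)},V^{(j,z')}\bigr)-\Gamma(U,V).
\]
In both integrals we sum over $j$ and integrate $(z,z')$ against $\hat\mu_j$. In $\mathcal I_1$ we set $y=z$, and in $\mathcal I_2$ we integrate $y$ independently against $\mu_j$. Thus each of $(j,y)$, $(j,z)$ and $(j,z')$ is distributed according to $\nu$.

Let $P_{\alpha\beta}$ and $Q_{\alpha\beta}$ be obtained from $H_{\alpha,(j,z)}(U)$ and $H_{\alpha,(j,z')}(V)$ by centering in $\alpha$. The product rule gives $\Xi_\beta=\Xi_\beta'+\Xi_\beta''$, where
\[
\Xi'_\beta=\int\bigl(P_{\alpha\beta}\otimes\nabla_\alpha W(V)+\nabla_\alpha W(U)\otimes Q_{\alpha\beta}\bigr)d\alpha,\qquad\Xi''_\beta=\int P_{\alpha\beta}\otimes Q_{\alpha\beta}\,d\alpha .
\]
We call $F^{(3)}(M)[B_\beta\otimes\Xi'_\beta]$ the principal part of the integrand.

Consider first the rest of the integrand, and put $\hat R_\beta=\max\{R_{X,(j,y)},R_{U,(j,z)},R_{V,(j,z')}\}$. By \eqref{sw1} with $k=2$ and homogeneity, $\tn{\Xi'_\beta}\le2\hat\sigma\hat R_\beta$ and $\tn{\Xi''_\beta}\le\hat R_\beta^2$. So for a large index the rest is at most $C\lambda^3(\hat\sigma\hat R_\beta^2+\hat R_\beta^3)$, which is covered by \eqref{large}. On the small indices we again expand to all orders. We use \eqref{sw2} for the terms with $\Xi'$ and $k\ge2$ factors $B_\beta$, and \eqref{sw3} for the terms with $\Xi''$ and $k\ge1$ such factors. Summing over $k$ gives the bound
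\[
C\bigl(\lambda^4\hat\sigma^2(\hat\sigma+\hat\chi)R+\lambda^3\hat\sigma^2R\bigr)F(M).
\]
By \eqref{holder}, and since $\lambda\omega_0\le1$, the rest contributes at most $C(\lambda\omega_0)^3(\varphi(t)+de^{-r})$ in expectation.

Next consider the principal parts. Taking their difference centers $B_\beta$. Under $\hat\mu_j$, the point $z'$ equals $z$ with probability $s$ and is independent of $z$ otherwise. Also, the centering of $P$ and $Q$ may be dropped against the centered factors $\nabla_\alpha W$. Hence the difference equals $\sqrt t\,F^{(3)}(M)[T_{U,V}+sT_{V,U}]$, where
\[
T_{U,V}=\iint\nabla_\beta W(X)\otimes H_{\alpha\beta}(U)\otimes\nabla_\alpha W(V)\,d\alpha\,d\beta
\]
and both indices again range over $\nu$. Evaluate a word at $T_{U,V}$.
\begin{itemize}
\item If $H$ is the middle factor, the value is at most $\sigma_X\chi_U\sigma_V$.
\item If $H$ is the left factor, integrate first over the index that it shares with the middle factor. Since $H_{\alpha\beta}=H_{\beta\alpha}$, the definition of $\tau$ and the Cauchy--Schwarz inequality give the bound $\tau_{U,X}\sigma_V$ or $\tau_{U,V}\sigma_X$.
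\item If $H$ is the right factor, take adjoints to reduce to the previous case.
\end{itemize}
The same applies to $T_{V,U}$. Each of the pairs $(U,X)$, $(V,X)$, $(U,V)$ and $(V,U)$ has the law of $(X,X^{s''})$ for some $s''\in\{s,s',ss'\}$. Therefore
\[
\bigl\|\,\tn{T_{U,V}+sT_{V,U}}\,\bigr\|_{r/3}\le C(\sigma^2\chi+\sigma\tau).
\]
By \eqref{regular} and \eqref{holder}, the principal parts contribute at most $C(\lambda\omega)^3(\varphi(t)+e^{-r})$.

\emph{Step 3: conclusion.} Inserting Step 2 into \eqref{step1} gives
\[
|\varphi'(t)|\le Ct^{-1/2}(\lambda\omega)^3\bigl(\varphi(t)+de^{-r}\bigr),
\]
and \eqref{comp} follows by integration. The parameter $\tau$ entered only through the principal parts. Under the additional hypothesis on $F^{(3)}$, we can rotate each trace so that $H$ becomes the middle factor, and a normalized trace is an average of words with that order of factors. The principal parts are then at most $C\lambda^3\hat\sigma^2\hat\chi$. As $\varphi\le1$ and $de^{-r}\le1$, we obtain $|\varphi'(t)|\le Ct^{-1/2}(\lambda\omega_0)^3$.
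\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Let $q=\lceil r/2\rceil$, and let $Z_x$ be as in Lemma \ref{tests}. Put
\[
I_{\rm out}=\{x\in\epsilon\Z:\dist(x,K)\ge6\epsilon\},\qquad I_{\rm in}=\{x\in\epsilon\Z:\dist(x,K)\le\epsilon\},
\]
and
\[
S=2^q\sum_{x\in I_{\rm out}}Z_x+d\,37^{-q}\sum_{x\in I_{\rm in}}\frac1{Z_x},\qquad F=\frac S{1+S}.
\]
By Lemma \ref{tests}, $F$ is $(16q/\epsilon)$-regular.

Suppose that $d_H(\spec M,K)>7\epsilon$. If an eigenvalue is at distance more than $7\epsilon$ from $K$, then $Z_x\ge2^{-q}$ for some $x\in I_{\rm out}$. If a point of $K$ is at distance more than $7\epsilon$ from the spectrum, then $Z_x\le d\,37^{-q}$ for some $x\in I_{\rm in}$. In both cases $F(M)\ge1/2$.

Suppose instead that $d_H(\spec M,K)\le\epsilon$. Then every $x\in I_{\rm out}$ is at distance at least $5\epsilon$ from the spectrum, so
\[
\sum_{x\in I_{\rm out}}Z_x\le2d\sum_{l\ge5}(1+l^2)^{-q}\le13d\cdot26^{-q}.
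\]
Every $x\in I_{\rm in}$ is within $2\epsilon$ of an eigenvalue, so $|I_{\rm in}|\le5d$ and $Z_x\ge5^{-q}$. Since $37/5>e^2$, we get $F(M)\le S\le18d^2e^{-r}$.

For $\epsilon>Cr\omega$ with $C$ large, the right side of \eqref{comp} is at most $\log(3/2)$. Thus $\E F(W)\le\frac32\E F(G)+\frac12de^{-r}$, and likewise with $W$ and $G$ interchanged. This proves (a).

(b) Let $S=\tr\exp\bigl(\frac{2r}\epsilon(M-x-\frac\epsilon2)\bigr)$. Then $F=S/(1+S)$ is $(8r/\epsilon)$-regular. We have $F\le de^{-r}$ if $\lambda_{\max}(M)\le x$, and $F\ge1-e^{-r}$ if $\lambda_{\max}(M)>x+\epsilon$. Moreover $|\E F(W)-\E F(G)|\le C(r\omega/\epsilon)^3$. This follows from \eqref{comp} if $8r\omega/\epsilon\le c$, and it is trivial otherwise.

(c) With $q=1$, consider the $(2/\epsilon)$-regular function
\[
F(M)=\frac1{\pi\epsilon d}\int_{-\infty}^xZ_y(M)\,dy=\frac12+\frac1{\pi d}\int_0^\infty\tr\sin\Bigl(\frac{\theta(x-M)}\epsilon\Bigr)\frac{e^{-\theta}}\theta\,d\theta .
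\]
By Duhamel's formula applied to the last expression, $F$ satisfies the additional hypothesis of Proposition \ref{compare}. Let $\kappa$ be the Cauchy law of scale $\epsilon$, so that $\E F(W)=\mathcal F_W*\kappa(x)$. Then
\[
\sup|(\mathcal F_W-\mathcal F_G)*\kappa|\le C(\omega_0/\epsilon)^3,
\]
which is again trivial if $\omega_0/\epsilon$ is not small.

Let $\delta=\sup|\mathcal F_W-\mathcal F_G|$. By monotonicity of $\mathcal F_W$, there is an interval of length $6\epsilon$ on which $\mathcal F_W-\mathcal F_G$, or its negative, is at least $\delta-7L\epsilon$. Since $\kappa([-3\epsilon,3\epsilon])\ge3/4$, evaluating the convolution at the midpoint gives $\delta/2\le C(\omega_0/\epsilon)^3+7L\epsilon$. Now optimize in $\epsilon$.
\end{proof}

\section{Proofs of Corollary \ref{sparse} and Theorem \ref{kernel}}\label{sec:appl}

\begin{proof}[Proof of Corollary \ref{sparse}]
Let $\varrho_x^2=\max_j\int R_{x,(j,y)}^2\,\mu_j(dy)$. By Jensen's inequality, $\|\varrho_X\|_r\le R$. For $\beta=(j,y)$, the Hessian $H_{\alpha\beta}$ vanishes unless $\alpha$ lies in the set $\mathcal N_j$ of pairs whose coordinate is one of the at most $\Delta$ neighbours of $j$. For $f,g\in L^2(\nu;\C^d)$ of norm one,
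\[
\Bigl|\iint f_\alpha^*H_{\alpha\beta}g_\beta\Bigr|\le\int|g_\beta|\,R_{x,\beta}\Bigl(\int_{\mathcal N_j}|f_\alpha|^2d\alpha\Bigr)^{1/2}d\beta\le\sqrt\Delta\,\varrho_x .
\]
So $\chi\le\sqrt\Delta\,R$. For $\alpha=(i,y)$ we have $\int_{\mathcal N_i}\|\nabla_\beta W(x')\|^2d\beta\le4\Delta\varrho_{x'}^2$. Hence
\[
\Bigl|\int u^*H_{\alpha\beta}(x)Y\nabla_\beta W(x')\,d\beta\Bigr|^2\le4\Delta\varrho_{x'}^2\int|H_{\alpha\beta}(x)u|^2d\beta .
\]
Integrating in $\alpha$ gives $\tau_{x,x'}\le2\sqrt\Delta\,\sigma_x\varrho_{x'}$, and H\"older's inequality finishes the proof.
\end{proof}

From now on, constants may depend on $p$ and $\sup|h|$. For a random variable $\xi\ge0$ and a number $\mathfrak a$, we write $\xi\lesssim\mathfrak a$ if $\|\xi\|_t\le Ct^C\mathfrak a$ for all $t\ge\max\{4,\log(dm)\}$. This relation is preserved by products, and by maxima over at most $d^2$ variables.

We need the matrix Rosenthal inequality \cite[Section 7]{MJCFT}. For independent positive operators $Z_a$, and with $\|\cdot\|_{S_t}$ the Schatten norm, it states that
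\[
\Bigl(\E\Bigl\|\sum_aZ_a\Bigr\|_{S_t}^t\Bigr)^{1/t}\le C\Bigl\|\sum_a\E Z_a\Bigr\|_{S_t}+Ct\Bigl(\sum_a\E\|Z_a\|_{S_t}^t\Bigr)^{1/t}.
\]
The constant does not depend on the dimension, so the inequality holds in separable Hilbert spaces. We have $\|Z\|_{S_t}\le e\|Z\|+e^{1-t}\tr Z$ for $Z\ge0$. Below there are at most $d$ summands, each with trace $\lesssim1$. So we may replace Schatten norms by operator norms and the last sum by a maximum, at the cost of an additive term $\lesssim1/m$.

\begin{lemma}\label{masked}
Let $\xi_1,\dots,\xi_d$ be i.i.d., and let $\kappa(\xi,\xi')$ be a kernel whose values are Hilbert--Schmidt operators. Let $m^{-1/2}\le\mathfrak b\le\mathfrak a\le1$. Suppose that $\kappa=\kappa(\xi_1,\xi_2)$ satisfies $\|\kappa\|_{\HS}\lesssim\mathfrak a$ and $\|\E[\kappa\kappa^*\,|\,\xi_1]\|\lesssim\mathfrak b^2$. Then
\begin{equation}\label{row}
\Bigl\|\sum_bw_{ab}^2\,(\kappa\kappa^*)(\xi_a,\xi_b)\Bigr\|\lesssim\mathfrak b^2+w_*^2\mathfrak a^2 .
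\end{equation}
Suppose also that $\|\E[\kappa^*\kappa\,|\,\xi_2]\|\lesssim\mathfrak b^2$, and let $\mathcal K$ be the integral operator with kernel $\kappa$ between the vector-valued $L^2$ spaces of the law of $\xi_1$. Then
\begin{equation}\label{block}
\bigl\|\bigl(w_{ab}\,\kappa(\xi_a,\xi_b)\bigr)_{a,b}\bigr\|\lesssim\|w\|\,\|\mathcal K\|+\mathfrak b+w_*\mathfrak a .
\end{equation}
If $\mathfrak b=\mathfrak a$, both conditional hypotheses follow from $\|\kappa\|_{\HS}\lesssim\mathfrak a$.
\end{lemma}

\begin{proof}
The bound \eqref{row} is Rosenthal's inequality conditionally on $\xi_a$, and the last assertion is Jensen's inequality. For \eqref{block}, the decoupling inequality \cite[Theorem 3.1.1]{dlPG} lets us replace the second arguments $\xi_b$ by independent copies $\xi_b'$, at the cost of an absolute factor in every $L^t$ norm. Given $\xi'$, the block rows $\mathsf R_a$ are independent, and $\|\mathsf R_a\|^2$ obeys \eqref{row}. By Rosenthal's inequality it remains to bound $\|\sum_a\E[\mathsf R_a^*\mathsf R_a\,|\,\xi']\|$.

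This norm equals $\|\sum_b\mathsf L_b\mathsf L_b^*\|$, where $\mathsf L_b=(w_{ab})_a\otimes\kappa(\cdot,\xi_b')$ maps into $\R^d\otimes L^2$. The $\mathsf L_b$ are independent, $\|\mathsf L_b\|\lesssim\mathfrak b$, and $\sum_b\E\mathsf L_b\mathsf L_b^*=w^2\otimes\mathcal K\mathcal K^*$. One more application of Rosenthal's inequality proves \eqref{block}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
We write the indices as $a\alpha$, where $a$ is a row and $\alpha=(i,y)$ refers to a variable in that row. Let $\phi_a=(h(X_{a,i},i\in S))_S\in\R^N$, so that $\E\phi_a\phi_a^*=I$. Let $J_a$ and $J_a^{(2)}$ be the operators into $\R^N$ with kernels $D_\alpha\phi_a$ and $D_\alpha D_\beta\phi_a$. The latter is again set to zero when $\alpha$ and $\beta$ refer to the same variable.

\emph{Step 1: basic estimates.} Each set $S$ contains $p$ indices, and each index lies in $pN/m$ sets. Since $h$ is bounded, the Cauchy--Schwarz inequality gives the following deterministic bounds, for every $\beta$ and every $f$ of $L^2$ norm one:
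\begin{equation}\label{det}
\begin{gathered}
\|J_a\|_{\HS}^2+\|J_a^{(2)}\|_{\HS}^2\le CN,\qquad|D_\beta\phi_a|^2+\int|D_\alpha D_\beta\phi_a|^2d\alpha\le CN/m,\\
\|J_a\|^2+\int\Bigl|\int f_\alpha D_\alpha D_\beta\phi_a\,d\alpha\Bigr|^2d\beta\le CN/m .
\end{gathered}
\end{equation}
A completely degenerate sum $\sum_SV_S$ of order at most $p$ with values in a Hilbert space has $L^t$ norm at most $Ct^{p/2}(\sum_S\sup|V_S|^2)^{1/2}$ for $t\ge2$; see \cite[Chapter 3]{dlPG}. For a deterministic operator $Z$ on $\R^N$ with values in a Hilbert space, each of $Z\phi_a$, $ZD_\alpha\phi_a$ and $ZD_\alpha D_\beta\phi_a$ is a combination of at most four such sums. These run over the sets $S$ that contain the differentiated indices. So Minkowski's inequality gives
\begin{equation}\label{hyper}
\bigl\|\,\|Z\mathsf J\|_{\HS}\bigr\|_t\le Ct^{p/2}\|Z\|_{\HS}\qquad\text{for }\mathsf J\in\{\phi_a,J_a,J_a^{(2)}\}.
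\end{equation}
In particular $\|\E\mathsf J\mathsf J^*\|\le C$.

Define vectors in $\R^d$ and operators by
\begin{gather*}
\bff_{a\alpha}(b)=\frac{w_{ab}}{\sqrt N}\langle D_\alpha\phi_a,\phi_b\rangle,\qquad\bg_{a\alpha\beta}(b)=\frac{w_{ab}}{\sqrt N}\langle D_\alpha D_\beta\phi_a,\phi_b\rangle,\\
K_{ab}=\frac{w_{ab}}{\sqrt N}J_a^*J_b .
\end{gather*}
With $\be_a$ the standard basis vectors and $b\ne a$, we have
\begin{gather*}
D_{a\alpha}W=\be_a\bff_{a\alpha}^*+\bff_{a\alpha}\be_a^*,\qquad H_{a\alpha,a\beta}=\be_a\bg_{a\alpha\beta}^*+\bg_{a\alpha\beta}\be_a^*,\\
H_{a\alpha,b\beta}=K_{ab}(\alpha,\beta)(\be_a\be_b^*+\be_b\be_a^*).
\end{gather*}
Let $\mathsf P_a$ and $\mathsf Q_a$ be the operators into $\C^d$ with columns $\bff_{a\alpha}$ and $\bg_{a\alpha\beta}$. Put $\mathsf P=(\mathsf P_1,\dots,\mathsf P_d)$, $\mathsf Q=(\mathsf Q_1,\dots,\mathsf Q_d)$ and $\mathsf K=(K_{ab})_{a,b}$. Let $\gamma_a$ be the norm of the map $(\mathbf v_\beta)_\beta\mapsto(\int\bg_{a\alpha\beta}^*\mathbf v_\beta\,d\beta)_\alpha$. We claim that
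\begin{gather}
\|\mathsf P_a\|_{\HS},\ \|\mathsf Q_a\|_{\HS},\ \sum_b\|K_{ab}\|_{\HS}^2,\ \|\mathsf P\|,\ \|\mathsf Q\|\ \lesssim\ 1,\label{E1}\\
\|K_{ab}\|_{\HS},\ \|\mathsf P_a\|,\ \gamma_a,\ \|\mathsf K\|\ \lesssim\ \eta .\label{E2}
\end{gather}
The Hilbert--Schmidt bounds follow from \eqref{hyper}, applied conditionally on row $a$, and from \eqref{det}. For the others we use Lemma \ref{masked}, with $\xi_a$ the $a$-th row and $\mathfrak a=1$.
\begin{itemize}
\item For $\|\mathsf P_a\|$ and $\gamma_a$, apply \eqref{row} to $\kappa=N^{-1/2}J_a^*\phi_b$ and to the operator with kernel $N^{-1/2}\langle D_\alpha D_\beta\phi_a,\phi_b\rangle$. The second line of \eqref{det} allows $\mathfrak b=m^{-1/2}$.
\item For $\|\mathsf P\|$, $\|\mathsf Q\|$ and $\|\mathsf K\|$, apply \eqref{block} to kernels $N^{-1/2}\mathsf J_a^*\mathsf J'_b$, with $\mathsf J,\mathsf J'$ as in \eqref{hyper}. These have $\|\mathcal K\|\le CN^{-1/2}$. Take $\mathfrak b=1$ for $\mathsf P$ and $\mathsf Q$. For $\mathsf K$ we may take $\mathfrak b=m^{-1/2}$, because $\|\E[J_a^*J_bJ_b^*J_a\,|\,\xi_a]\|\le C\|J_a\|^2$.
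\end{itemize}

\emph{Step 2: the parameters $\sigma$, $R$ and $\chi$.} Since $\bff_{a\alpha}(a)=0$, we have $(D_{a\alpha}W)^2=|\bff_{a\alpha}|^2\be_a\be_a^*+\bff_{a\alpha}\bff_{a\alpha}^*$, and similarly for the Hessian. So \eqref{E1} gives $\sigma_X\lesssim1$. Next,
\[
R_{X,b\beta}^2\le|\bff_{b\beta}|^2+\int|\bg_{b\alpha\beta}|^2d\alpha+\sum_a\int K_{ab}(\alpha,\beta)^2d\alpha\lesssim1/m
\]
uniformly in $b$ and $\beta$, by \eqref{hyper} conditionally on row $b$ and by \eqref{det}. As $\nu$ has mass $dm\le e^r$, we get $R\le Cr^Cm^{-1/2}$.

The Hessian is a sum of four kernels. The two with $b=a$ are adjoint to each other and have norm $\max_a\gamma_a$. The kernel $K_{ab}\be_a\be_b^*$ has norm $\|\mathsf K\|$. The kernel $K_{ab}\be_b\be_a^*$ is a direct sum of the blocks $K_{ab}$, up to a permutation. Hence $\chi_X\lesssim\eta$ by \eqref{E2}.

\emph{Step 3: the parameter $\tau$.} Fix $s$. Let primes denote objects evaluated at $X^s$, with $\nabla_\beta$ in place of $D_\beta$. Thus $\nabla_{b\beta}W(X^s)=\be_b\bff_{b\beta}'^*+\bff'_{b\beta}\be_b^*$. Centering composes $J_b$ and $\mathsf P_b$ with an orthogonal projection, so the primed operators obey the same bounds.

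Split $u^*H_{a\alpha,b\beta}(X)$ into its four parts and $\nabla_{b\beta}W(X^s)$ into its two parts. This splits the $L^2$ norm that defines $\tau_{X,X^s}$ into eight terms. Seven of them are bounded by the maxima over $a,b$ of the following entries.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|c|c}
\text{part of }u^*H_{a\alpha,b\beta}&\text{times }Y\be_b\bff_{b\beta}'^*&\text{times }Y\bff'_{b\beta}\be_b^*\\\hline
\bar u_a\,\bg_{a\alpha\beta}^*\quad(b=a)&\|\mathsf Q_a\|_{\HS}\|\mathsf P_a'\|&\gamma_a\|\mathsf P_a'\|_{\HS}\\
(u^*\bg_{a\alpha\beta})\,\be_a^*\quad(b=a)&\|\mathsf Q\|\,\|\mathsf P_a'\|&\|\mathsf Q\|\,\|\mathsf P_a'\|\\
\bar u_b\,K_{ab}(\alpha,\beta)\,\be_a^*&\|K_{ab}\|_{\HS}\|\mathsf P'\|&\|K_{ab}\|_{\HS}\|\mathsf P_b'\|_{\HS}\\
\bar u_a\,K_{ab}(\alpha,\beta)\,\be_b^*&\text{see below}&(\sum_l\|K_{al}\|_{\HS}^2)^{1/2}\|\mathsf P_b'\|
\end{array}
\]
In the left column, the term is $\mathsf P'_a$ or $\mathsf P'$ applied to a function of $\beta$ or of $(b,\beta)$. For instance, the square of the third entry's term is at most
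\[
\|\mathsf P'\|^2\sum_{a,b}|u_b|^2|Y_{ab}|^2\|K_{ab}\|_{\HS}^2,\qquad\text{and}\qquad\sum_a|Y_{ab}|^2\le1 .
\]
In the right column, different $b$ give orthogonal contributions. The first entry follows from the definition of $\gamma_a$. The other three follow from the Cauchy--Schwarz inequality in $\beta$, together with
\[
\int|\be_b^*Y\bff'_{b\beta}|^2d\beta\le\|\mathsf P_b'\|^2,\qquad\sum_a\int|\be_a^*Y\bff'_{b\beta}|^2d\beta\le\|\mathsf P'_b\|_{\HS}^2 .
\]
By \eqref{E1} and \eqref{E2}, all seven entries are $\lesssim\eta$.

The eighth term is at most the maximum over $a$ of $(\sum_l\|\mathbf z_l\|_{L^2}^2)^{1/2}$, where
\[
\mathbf z_l=\sum_bY_{bb}\,w_{ab}\,w_{bl}\,\kappa_{bl},\qquad\kappa_{bl}=N^{-1}J_a^*J_bJ_b'^*\phi_l' .
\]
The vector $\mathbf z_a$ is the $a$-th block row of $\mathsf K$ applied to $(Y_{bb}\bff'_{b\beta}(a))_{b,\beta}$. So its norm is at most $\|\mathsf K\|\|\mathsf P'\|\lesssim\eta$. Since $\sum_b|Y_{bb}w_{ab}|^2\le1$, the remaining $\mathbf z_l$ contribute at most the norm of the block operator $(w_{bl}\kappa_{bl}^*)_{b,l\ne a}$, which no longer involves $Y$.

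We bound this norm by \eqref{block}, conditionally on row $a$, taking for $\xi_b$ the pair formed by the $b$-th rows of $X$ and $X^s$. Use \eqref{hyper} in $\xi_l$, then $\|J_b'\|^2\le CN/m$, and then \eqref{hyper} in $\xi_b$. This gives $\|\kappa_{bl}\|\lesssim m^{-1/2}$, so we may take $\mathfrak a=\mathfrak b=m^{-1/2}$.

To bound $\|\mathcal K\|$, let $g(\xi_l)$ have $L^2$ norm one, and put $Z=\E[g(\xi_l)\phi_l'^*]$. Bessel's inequality gives $\|Z\|_{\HS}\le1$, and
\[
|(\mathcal Kg)(\xi_b)|=N^{-1}\bigl|\langle J_a^*J_b,\,ZJ_b'\rangle_{\HS}\bigr|\le N^{-1}\|J_a^*J_b\|_{\HS}\|ZJ_b'\|_{\HS}.
\]
By \eqref{hyper} with $t=4$ and by \eqref{det}, the right side has $L^2$ norm at most $CN^{-1/2}$. So the eighth term is also $\lesssim\eta$, and $\tau_{X,X^s}\lesssim\eta$ uniformly in $s$.

Altogether $\omega\le Cr^C\eta^{1/4}$. The last assertion of the theorem follows from Corollary \ref{free} with $r=6\log(dm)$, because $\sigma_G\le1$ and $v\le\sqrt2\,w_*$.
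\end{proof}

\end{document}
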